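\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\DEV}{\mathrm{DEV}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Sharp deviations of polynomials]{Sharp moderate and large deviations of polynomials, and upper tails in sparse random hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the asymptotic log probability of deviations of an arbitrary polynomial of bounded degree in independent Bernoulli variables. We prove that the deviation which has probability $e^{-b}$ is asymptotically given by the naive mean-field approximation, up to an error of order $\sqrt b$ times the Hilbert--Schmidt norm of a weighted Hessian. The constants depend neither on the number of variables nor on the density, and nothing is assumed about the complexity of the gradient.

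We deduce that the approximation is valid for the upper tail of the number of copies of any fixed hypergraph of maximum degree $\Delta$ in a sparse random hypergraph, down to density $n^{-1/\Delta}(\log n)^{O(1)}$. If no two of its vertices share $\Delta$ edges, we determine the rate up to a $(1+o(1))$ factor for large deviations and a range of moderate deviations. The answer corrects a conjecture of Liu and Zhao. For cliques we reach the appearance threshold up to a polylogarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}

How likely is a subgraph count, or any other polynomial of low degree in independent bits, to exceed its mean by a given amount? This question has a large literature, which we discuss in Section~\ref{sec:hyp}. Most sharp answers concern one family of polynomials and deviations of one size. Alvarado, de Oliveira and Griffiths~\cite{AOG} considered triangle count deviations of essentially all sizes and found the log probability up to a constant factor. They asked for its asymptotic value, and for extensions beyond triangles.

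We shall prove a single theorem which applies to all polynomials, densities and scales, and which gives the asymptotic answer whenever an explicit error term is small. We state it first, and then apply it to the upper tail problem for random hypergraphs.

\subsection{Our results for polynomials}

Let $N\ge2$, $0<p\le1/2$ and $\ell:=\log(1/p)$. Let $\xi\in\{0,1\}^N$ have independent coordinates of mean $p$, and let $f$ be a multilinear polynomial with real coefficients. Following~\cite{AOG}, we let $\DEV_f(b)$ be the least $a$ such that
\[
\PP\big(f(\xi)>\E f+a\big)\le e^{-b}.
\]
We distinguish two possible causes of a deviation.

\textbf{Tilting:} The coordinates may behave like independent bits with different means $x\in[0,1]^N$. This moves the mean of $f$ to $f(x)$, at the entropic cost
\[
I(x):=\sum_i I_p(x_i),\qquad I_p(x):=x\log\frac xp+(1-x)\log\frac{1-x}{1-p}.
\]
Raising the edge density of $G(n,p)$ is a tilt, and so is planting a star, a hub or a clique. The best deviation available in this way is
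\[
M_f(b):=\max\{f(x)-\E f:\ I(x)\le b\}.
\]
The \emph{naive mean-field approximation} asserts that $\DEV_f(b)\approx M_f(b)$. We also set $L_f(b):=\max\{M_f(b),M_{-f}(b)\}$. If $f$ has non-negative coefficients then $L_f=M_f$, since $I_p(p+u)\le I_p(p-u)$ for $0\le u\le p$.

\textbf{Correlation:} The coordinates may also become correlated, as happens when many disjoint triangles are added to a very sparse graph. We measure this effect by the weighted Hessian
\[
h^f_{ij}(\xi):=(\xi_i-p)(\xi_j-p)\,\partial_i\partial_jf(\xi).
\]
For an array $h$ let $\|h\|_{(b)}:=\min\{\|h'\|_1+\sqrt b\,\|h''\|_2: h=h'+h''\}$, where both norms are entrywise. This is at most $\sqrt b$ times the Hilbert--Schmidt norm. Define
\[
K_f(b):=\Big(\E\,\|h^f(\xi)\|_{(b)}^{\,b}\Big)^{1/b}.
\]

Our main theorem says that $K_f(b)$ controls everything which tilting misses.

\begin{theorem}\label{thm:main}
For all $d$ and $\eps>0$ there is $C=C(d,\eps)$ such that, for all $N$ and $p$, every multilinear polynomial $f$ of degree at most $d$ satisfies
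\begin{align}
\DEV_f(b)&\le M_f(b)+\eps L_f(b)+CK_f(b)&&\text{for all } b\ge C,\label{eq:up}\\
\DEV_f(b)&\ge M_f(b)-\eps L_f(b)&&\text{for all } b\ge C\ell\log N.\label{eq:low}
\end{align}
\end{theorem}

\begin{remark}
The error term is attained. If $p=1/2$, $f=\sum_i(\xi_{2i-1}-p)(\xi_{2i}-p)$ and $1\ll b\ll N$, then $L_f(b)=O(b)$, while $\DEV_f(b)$ and $K_f(b)$ both have order $\sqrt{bN}$.
\end{remark}

The first general criterion for the mean-field approximation is due to Chatterjee and Dembo~\cite{CD}. Their criterion, and those of Eldan~\cite{Eld}, Austin~\cite{Aus} and Augeri~\cite{Aug}, require the set of gradients of $f$ to have small covering numbers or small width. Hilbert--Schmidt criteria are known for free energies of order $N$~\cite{BM,JKR} and under log-concavity~\cite{LMY}. Kozma and Samotij~\cite{KS} gave a degree criterion for lower tail large deviations of counting polynomials. In a different direction, moment estimates such as those of Meller~\cite{Mel} cover all scales, but only up to constant factors.

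The error term is particularly simple when codegrees are bounded.

\begin{cor}\label{cor:lin}
Let $f$ count the edges of a $d$-uniform hypergraph on $[N]$ which lie in $\{i:\xi_i=1\}$, and suppose that every pair lies in at most $D$ edges. For each $\eps>0$ there is $C=C(d,D,\eps)$ such that
\[
|\DEV_f(b)-M_f(b)|\le\eps M_f(b)+C\big(\sqrt{b\,\E f}+b\big)\qquad\text{for all } b\ge C\ell\log N.
\]
\end{cor}

The last term is Bernstein's bound for a Poisson variable of mean $\E f$. The corollary covers arithmetic progressions, whose upper tail was determined in~\cite{HMS,HMS2}, and triangles. For triangles in $G(n,p)$ with $p\gg n^{-1/2}$ and $(\log n)^2\ll b\le pn^2$, a uniform tilt and a clique give $M_f(b)=\Omega\big(b^{1/2}n^2p^{5/2}+(b/\ell)^{3/2}\big)$, which dominates the error. So $\DEV_f(b)=(1+o(1))M_f(b)$ there, across the normal, star, hub and clique regimes of~\cite{AOG}.

\subsection{Results for random hypergraphs}\label{sec:hyp}

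Fix a $k$-uniform hypergraph $H$ of maximum degree $\Delta\ge2$. Let $N_H$ be the number of labelled copies of $H$ in the binomial random $k$-uniform hypergraph $G^{(k)}(n,p)$. It is a polynomial in $N=\binom nk$ variables. We write $\mu:=\E N_H$ and $q:=p^\Delta$, and set
\begin{align*}
r_H(\delta,p,n)&:=-\log\PP\big(N_H\ge(1+\delta)\mu\big),\\
\Phi(\delta)&:=\min\{I(x):N_H(x)\ge(1+\delta)\mu\}.
\end{align*}

For graphs and fixed $\delta$, Janson, Oleszkiewicz and Ruci\'nski~\cite{JOR} found $r_H$ up to a factor $\ell$. Chatterjee and Dembo~\cite{CD} showed that $r_H\sim\Phi$ when $p$ decays slowly, and $\Phi$ was evaluated by Lubetzky and Zhao~\cite{LZ} and by Bhattacharya, Ganguly, Lubetzky and Zhao~\cite{BGLZ}. Harel, Mousset and Samotij~\cite{HMS} and Basak and Basu~\cite{BB} then settled regular graphs. Irregular graphs with $p\gg n^{-1/\Delta}$ were settled by Basak and Karmakar~\cite{BK} and by Cohen Antonir, Harel, Mousset and Samotij~\cite{CHMS}. The latter authors also showed that the mean-field approximation may fail polynomially below this density.

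Much less is known for $k\ge3$. Cook, Dembo and Pham~\cite{CDP} justified the approximation for fixed $\delta$, in a range of $p$ which in general stops polynomially short of $n^{-1/\Delta}$. Liu and Zhao~\cite{LiuZ} conjectured a formula for $\Phi$, and proved it for cliques and one further hypergraph. Cook and Nguyen~\cite{CN} confirmed it for several other classes.

\begin{theorem}\label{thm:nmf}
For every $H$ there is $C$ such that the following holds. If $p\to0$, $\delta=O(1)$ and $\delta np^\Delta\ge(\log n)^C$, then for each fixed $\eps\in(0,1)$ and all large $n$,
\begin{equation}\label{eq:nmf}
\Phi\big((1-\eps)\delta\big)\le r_H(\delta,p,n)\le\Phi\big((1+\eps)\delta\big).
\end{equation}
\end{theorem}

To describe $\Phi$ we extend the mixed hubs of~\cite{LiuZ}. A \emph{template} consists of a finite set $\Omega$ of classes, exponents $\tau:\Omega\to[0,1]$, sizes $c:\Omega\to(0,\infty)$ and a symmetric function $a:\Omega^k\to[0,1]$. We require that the classes of exponent $0$ have total size at most $1$, and that $a(\omega_1,\dots,\omega_k)=0$ unless $\sum_i\tau(\omega_i)=1$. A class stands for about $c\,q^{\tau}n$ vertices, and $a$ is the density planted between classes. For $\phi:V(H)\to\Omega$ let $S_\phi:=\{w:\tau(\phi(w))>0\}$. The \emph{volume} and the \emph{gain} of the template are
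\[
\sum_{\omega\in\Omega^k}a(\omega)\prod_{i}c(\omega_i)\qquad\text{and}\qquad\sum_{\phi}\ \prod_{w\in V(H)}c(\phi(w))\prod_{e\in H:\,e\cap S_\phi\ne\emptyset}a(\phi(e)),
\]
where the second sum is over those $\phi$ for which $S_\phi$ is a non-empty set of vertices of degree $\Delta$. Let $\rho_H(\delta)$ be the infimum of the volume over templates of gain at least $\delta$. It depends on neither $n$ nor $p$.

Call $H$ \emph{twin-free} if no two of its vertices lie together in $\Delta$ edges. Graphs, linear hypergraphs and cliques are all twin-free. Let $v_\Delta$ be the number of vertices of degree $\Delta$.

\begin{theorem}\label{thm:rate}
Let $H$ be twin-free. Under the assumptions of Theorem~\ref{thm:nmf},
\[
r_H(\delta,p,n)=(1+o(1))\binom nk\min_{0\le s\le\delta}\left\{\frac{(\delta-s)^2p}{2e(H)^2}+\rho_H(s)\,p^\Delta\log(1/p)\right\}.
\]
Moreover $\rho_H(s)=(1+o(1))ks/v_\Delta$ as $s\to0$.
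\end{theorem}

Thus the tail is normal for $\delta\ll p^{\Delta-1}\ell$, and is governed by a hub for $p^{\Delta-1}\ell\ll\delta\ll1$. For fixed $\delta$ the rate is $(\rho_H(\delta)+o(1))\binom nkp^\Delta\ell$.

Call a template \emph{simple} if $a$ is $\{0,1\}$-valued, distinct classes have distinct exponents, and the class of exponent $0$ has size $1$. The constant conjectured in~\cite{LiuZ} is an infimum over simple templates. (Only so-called stable maps $\phi$ are counted there, which can only increase it.) In general this constant is too large.

\begin{prop}\label{prop:ex}
There is a connected twin-free $4$-uniform $H$ such that, for all large $\delta$, every simple template of gain at least $\delta$ has volume at least $(1+c)\rho_H(\delta)$, where $c>0$ is a constant.
\end{prop}

For cliques we may go much sparser. The case $k=2$ of the next theorem is due to Harel, Mousset and Samotij~\cite{HMS}.

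\begin{theorem}\label{thm:clique}
Let $H$ be the complete $k$-uniform hypergraph on $s>k$ vertices, and fix $\delta>0$. There is $C$ such that, if $p\to0$ and $n^kp^\Delta\ge(\log n)^C$, then
\[
\frac{r_H(\delta,p,n)}{\binom nkp^\Delta\log(1/p)}\ \longrightarrow\ \begin{cases}\min\{\delta^{k/s},\,k\delta/s\}&\text{if } np^\Delta\to\infty,\\ \delta^{k/s}&\text{if } np^\Delta\to0.\end{cases}
\]
\end{theorem}

\subsection{An informal discussion of our approach}

Condition on an event of probability $e^{-b}$, reveal a small random sample of the coordinates, and let $x$ be the vector of conditional means of the others. Then $I(x)$ is at most about $b$, and we would like to show that $f(x)$ is close to $f$ on average. Revealing a sample to reduce correlations is a known device~\cite{Mon,RT}, which was used for mean-field bounds in~\cite{JKR,KS}.

As in~\cite{CD}, a coordinate may be replaced by its conditional mean if the corresponding partial derivative is approximately known. Our observation is that the gradient need not belong to any small set. It may simply be \emph{estimated from the sample}, and the variance of the natural unbiased estimator is governed by the Hessian.

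There are two difficulties. The conditional means depend on the very sample used for the estimate, so they may favour coordinates at which the estimate is poor. We charge this to their relative entropy, one coordinate at a time. Also, each replacement changes the polynomial, so we need a fresh sample for each of its $d$ factors.

\subsection{Overview of the article}

Section~\ref{sec:aux} collects our tools. The two halves of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:ub} and~\ref{sec:lb}. Section~\ref{sec:fin} describes near equality in Finner's inequality. In Section~\ref{sec:cod} we bound $K_f$ using codegrees and prove Corollary~\ref{cor:lin}. The results on hypergraphs are proved in Section~\ref{sec:var}, and Section~\ref{sec:conc} contains some open questions.

\section{Auxiliary results and inequalities}\label{sec:aux}

In Sections~\ref{sec:aux}--\ref{sec:lb} implicit constants depend only on $d$, unless indicated. For a random variable $g$ we write $\|g\|_s:=(\E|g|^s)^{1/s}$.

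\subsection{Relative entropy}

Since $I_p$ is the Legendre transform of $\log(1+p(e^y-1))$, we have
\begin{equation}\label{eq:young}
xy\le I_p(x)+p(e^y-1)\qquad\text{for all } x\in[0,1],\ y\in\mathbb R.
\end{equation}
Let $X$ be distributed as $\xi$ conditioned on an event $\A$ of probability at least $e^{-b}$. For $T\subseteq[N]$, let $e^{-\beta_T}$ be the conditional probability that $\xi\in\A$ given that $\xi_T$ takes the value $X_T$. Define $z(T)_i:=\E[X_i-p\mid X_T]$ for $i\notin T$, and $z(T)_i:=0$ for $i\in T$.

\begin{lem}\label{lem:pin}
Given $X_T$, the law of the remaining coordinates of $X$ has density at most $e^{\beta_T}$ with respect to the product measure. Moreover
\[
I(p+z(T))\le\beta_T\qquad\text{and}\qquad\E e^{\beta_T}\le e^b.
\]
\end{lem}

\begin{proof}
The density is an indicator function times $e^{\beta_T}$. So the relative entropy of this law is $\beta_T$, and it is at least the sum of the relative entropies of the marginals. Finally, $\E e^{\beta_T}$ is the sum of $\PP(\xi_T=y)/\PP(\A)$ over the possible values $y$ of $X_T$.
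\end{proof}

\subsection{Components of a polynomial}

Write $f=\sum_S\hat f(S)\chi_S$, where $\chi_S:=\prod_{i\in S}(\xi_i-p)$. For $1\le m\le d$ let $A_m$ be the symmetric $m$-linear form
\[
A_m(y^1,\dots,y^m):=\frac1{m!}\sum_{i_1,\dots,i_m\text{ distinct}}\hat f(\{i_1,\dots,i_m\})\,y^1_{i_1}\cdots y^m_{i_m},
\]
so that $f(p+y)-\E f=\sum_mA_m(y,\dots,y)$. For a colouring $\pi:[N]\to[m]$ let $f^\pi$ be the sum of the terms $\hat f(S)\chi_S$ in which $S$ has exactly one element of each colour.

\begin{lem}\label{lem:comp}
\textup{(i)} If $\Lambda\ge1$ and $I(p+y^l)\le\Lambda b$ for each $l$, then $|A_m(y^1,\dots,y^m)|=O(\Lambda^mL_f(b))$.

\textup{(ii)} $K_{f^\pi}(b)=O(K_f(b))$ for all $b\ge1$.
\end{lem}

\begin{proof}
Each coefficient of a polynomial of degree at most $d$ in $\lambda_1,\dots,\lambda_m$ is a fixed linear combination of $O(1)$ of its values on $[0,1/d]^m$.

For (i), use $f(p+\sum_l\lambda_ly^l/\Lambda)-\E f$. By convexity of $I$, its values have modulus at most $L_f(b)$. The coefficient of $\lambda_1\cdots\lambda_m$ is $m!\,A_m(y^1,\dots,y^m)/\Lambda^m$.

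For (ii), obtain $\xi'$ from $\xi$ by keeping coordinate $i$ with probability $\lambda_{\pi(i)}$ and resampling it otherwise, and let $f_\lambda:=\E[f(\xi')\mid\xi]$. As $h^f_{ij}=\sum_{S\ni i,j}\hat f(S)\chi_S$ for $i\ne j$, we have $h^{f_\lambda}(\xi)=\E[h^f(\xi')\mid\xi]$. So $K_{f_\lambda}(b)\le K_f(b)$ by Jensen's inequality. The coefficient of $\lambda_1\cdots\lambda_m$ in $f_\lambda$ is $f^\pi$, and $f\mapsto K_f(b)$ is a seminorm.
\end{proof}

We shall use the convex function $\varphi(u):=u^2/(1+|u|)$. It satisfies $\varphi(\lambda u)\le\lambda^2\varphi(u)$ for $\lambda\ge1$, and for every array $h$,
\begin{equation}\label{eq:phi}
\sum_{i,j}\varphi(h_{ij})\le b+\|h\|_{(b)}^2/b.
\end{equation}
Indeed, call the left hand side $\Sigma$ and put $y_{ij}:=h_{ij}/(1+|h_{ij}|)$. Then $\|y\|_\infty\le1$, $\|y\|_2^2\le\Sigma$ and $\langle h,y\rangle=\Sigma$. If $\Sigma\ge b$ this gives $\Sigma\le\sqrt{\Sigma/b}\,\|h\|_{(b)}$.

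\subsection{Inequalities for counting}

We write $\int$ for the average over a power of $[n]$, and $|B|:=\int1_B$ for a subset $B$ of such a power. Finner's inequality~\cite{Fin} states that if each $g_j\ge0$ depends only on the coordinates in $S_j$, and every coordinate lies in at most $D$ of the sets $S_j$, then
\begin{equation}\label{eq:finner}
\int\prod_jg_j\le\prod_j\Big(\int g_j^D\Big)^{1/D}.
\end{equation}

Next we recall the moment bound of~\cite{JOR}, see also~\cite{HMS}. If $g$ has non-negative coefficients and degree at most $d$, and $s$ is a positive integer, then
\begin{equation}\label{eq:jor}
\|g\|_s\le\max_{|W|\le ds}\E[g\mid\xi_i=1\text{ for all }i\in W].
\end{equation}
It follows by expanding $g^s$ one factor at a time.

The last lemma is in the spirit of the deletion method~\cite{JR}.

\begin{lem}\label{lem:del}
Let $R_1,\dots,R_d$ be independent binomial random sets, and let $G\ge0$ be a function of $d$ sets which is increasing and subadditive in each of them. Except with probability at most $4d\,2^{-u}$, we may delete at most $u$ elements from each $R_l$ so that the value of $G$ becomes at most $4^d\,\E G$.
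\end{lem}

\begin{proof}
Talagrand~\cite[Theorem 3.1.1]{Tal} proved that, for any event $\mathcal B$ in a product space, except with probability at most $2^{-u}\PP(\mathcal B)^{-2}$ there are two points of $\mathcal B$ such that all but at most $u$ coordinates of the random point agree with one of them. For $d=1$, take $\mathcal B=\{G\le2\E G\}$. After the deletion, $R_1$ lies in the union of two members of $\mathcal B$. In general, apply this to $\E[G\mid R_1]$, fix what remains of $R_1$, and use induction.
\end{proof}

\section{Polynomials -- upper bounds on deviations}\label{sec:ub}

We prove the following statement, in which the random tilt does not depend on $f$.

\begin{prop}\label{prop:mix}
For all $d$ and $\eps>0$ there is $C$ such that the following holds. Let $b\ge C$ and $\PP(\A)\ge e^{-b}$. There is a random vector $x$, with $I(x)\le b$ always, such that every $f$ of degree at most $d$ satisfies
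\[
\big|\E[f(\xi)\mid\A]-\E f(x)\big|\le\eps L_f(b)+CK_f(b).
\]
\end{prop}

This implies~\eqref{eq:up}, since the event $\A=\{f\ge\E f+\DEV_f(b)\}$ has probability at least $e^{-b}$. From now on we write $L=L_f(b)$ and $K=K_f(b)$.

Let $R\ge4d$ be a large integer and assume that $b\ge R^2$. Let $X$ be as in Lemma~\ref{lem:pin}, and let $u_1,\dots,u_N$ be uniform on $[0,1]$, independent of each other and of $X$. For $0\le t\le R$ define
\[
T_t:=\{i:u_i<t/R^2\},\qquad Z^t:=(X-p)1_{[N]\setminus T_t},\qquad z^t:=z(T_t).
\]
Thus $z^t=\E[Z^t\mid u,X_{T_t}]$.

\begin{lem}\label{lem:swap}
If $m\le d$ and $1\le t_1<\dots<t_m\le R$, then
\[
\E A_m(Z^{t_1},\dots,Z^{t_m})=\E A_m(z^{t_1},\dots,z^{t_m})+O_R(K).
\]
\end{lem}

Let us first see why this is sufficient.

\begin{proof}[Proof of Proposition~\ref{prop:mix}]
Put $\Lambda:=\max\{1,\max_{1\le t\le R}\beta_{T_t}/b\}$ and $x:=p+(\Lambda R)^{-1}\sum_{t=1}^Rz^t$. Lemma~\ref{lem:pin} and convexity give $I(x)\le b$. They also give $\PP(\Lambda>1+s)\le Re^{-sb}$, so $\E\Lambda^d=1+O(1/R)$.

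By Lemma~\ref{lem:comp}(i), every $A_m(z^{t_1},\dots,z^{t_m})$ is $O(\Lambda^mL)$. Hence, up to an error $O(L/R)$, the quantity $\E A_m(x-p,\dots,x-p)$ equals the average of $\E A_m(z^{t_1},\dots,z^{t_m})$ over \emph{distinct} $t_1,\dots,t_m\in[R]$. For such indices, Lemma~\ref{lem:swap} and the symmetry of $A_m$ give
\[
\prod_l\Big(1-\frac{t_l}{R^2}\Big)\,\E A_m(X-p,\dots,X-p)=\E A_m(z^{t_1},\dots,z^{t_m})+O_R(K).
\]
The product is $1+O(1/R)$, and the first term on the right is $O(L)$. Summing over $m$, we obtain $\E f(X)=\E f(x)+O(L/R)+O_R(K)$. It remains to choose $R$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:swap}]
For a colouring $\pi:[N]\to[m]$ with classes $V_1,\dots,V_m$, let
\[
B(y^1,\dots,y^m):=\sum_{i_1\in V_1,\dots,i_m\in V_m}\hat f(\{i_1,\dots,i_m\})\,y^1_{i_1}\cdots y^m_{i_m}.
\]
As $A_m$ is $m^m/m!$ times the average of $B$ over $\pi$, we may fix $\pi$ and prove the lemma for $B$. We replace $Z^{t_j}$ by $z^{t_j}$ for $j=1,\dots,m$ in turn. The change at step $j$ is
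\[
E_j:=\E\sum_{i\in V_j}(Z^{t_j}_i-z^{t_j}_i)\,a_i,\qquad a_i:=B(z^{t_1},\dots,z^{t_{j-1}},e_i,Z^{t_{j+1}},\dots,Z^{t_m}),
\]
where $e_i$ is a standard basis vector. We show that $E_j=O_R(K)$ in three steps.

\textbf{Step 1: estimating the gradient.} Let $t_0:=0$, $T':=T_{t_j}\setminus T_{t_{j-1}}$ and $Y:=(X-p)1_{T'}$. For $l>j$ let $c_l:=(R^2-t_l)/(t_j-t_{j-1})\in[1,R^2]$. Our estimate of $a_i$ is
\[
\hat a_i:=B(z^{t_1},\dots,z^{t_{j-1}},e_i,c_{j+1}Y,\dots,c_mY).
\]
It is determined by $u$ and $X_{T_{t_j}}$, so subtracting it from $a_i$ does not change $E_j$. We have $a_i-\hat a_i=\sum_{l>j}\rho^l_i$, where
\[
\rho_i^l:=B(z^{t_1},\dots,z^{t_{j-1}},e_i,c_{j+1}Y,\dots,c_{l-1}Y,\,Z^{t_l}-c_lY,\,Z^{t_{l+1}},\dots,Z^{t_m}).
\]
Each $\rho_i^l$ is determined by $u$ and $X_{T^*}$, where $T^*:=T_{t_j}\cup V_{j+1}\cup\dots\cup V_m$. So in $E_j$ we may replace $Z_i^{t_j}$ by its conditional expectation $z(T^*)_i$. It therefore suffices to prove that
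\begin{equation}\label{eq:goal}
\E\sum_{i\in V_j}y_i\rho_i^l=O_R(K)
\end{equation}
for each $l>j$, where $y:=p+z(T)$ and $T$ is either $T^*$ or $T_{t_j}$.

\textbf{Step 2: the sampling error.} Let $\mathcal H$ be generated by $X$, the set $T_{t_{j-1}}$, and the $u_i$ with $i\notin V_l$. We may write $\rho^l_i=\sum_{i'\in V_l}g_{ii'}\omega_{i'}$, where
\begin{align*}
\omega_{i'}&:=1_{i'\notin T_{t_l}}-c_l1_{i'\in T'},\\
g_{ii'}&:=(X_{i'}-p)\,B(z^{t_1},\dots,z^{t_{j-1}},e_i,c_{j+1}Y,\dots,c_{l-1}Y,e_{i'},Z^{t_{l+1}},\dots,Z^{t_m}).
\end{align*}
The $g_{ii'}$ are $\mathcal H$-measurable. Given $\mathcal H$, the $\omega_{i'}$ are independent and bounded by $R^2$, and they have mean zero by the choice of $c_l$.

Fix $\theta>0$. Let $\rho_i'$ be the part of $\rho_i^l$ coming from the $i'$ with $|g_{ii'}|\le\theta$, and let $s_i^2$ be the sum of $g_{ii'}^2$ over these $i'$. By Hoeffding's lemma,
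\[
\E\exp\big(\pm\rho_i'/\theta-R^4s_i^2/2\theta^2\big)\le1.
\]
We apply~\eqref{eq:young} pointwise to $y_i$ and this exponent. No independence is needed, and we obtain
\[
|\E y_i\rho_i'|\le\theta\,\E I_p(y_i)+\frac{R^4}{2\theta}\,\E y_is_i^2.
\]
The other $i'$ contribute at most $R^2|g_{ii'}|$ each to $|\rho_i^l|$. Since $\E I(y)\le\E\beta_T\le b$, the left hand side of~\eqref{eq:goal} has modulus at most
\begin{equation}\label{eq:step2}
\theta b+2R^4\theta\ \E\sum_{i\in V_j,\,i'\in V_l}y_i\,\varphi(g_{ii'}/\theta).
\end{equation}

\textbf{Step 3: returning to the product measure.} Given $(X,u)$, we construct $\tilde X\in\{0,1\}^N$ independently on each colour class. By a fresh coordinate we mean a new independent bit of mean $p$.
\begin{itemize}
\item On $V_s$ with $s<j$, the coordinates in $T_{t_s}$ are fresh, and the others are drawn from the conditional law of $X$ given $X_{T_{t_s}}$. On $V_j$ we do the same with $T$.
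\item On $V_s$ with $s>j$, we copy $X$ on $T'$ if $s<l$, everywhere if $s=l$, and outside $T_{t_s}$ if $s>l$. All other coordinates are fresh.
\end{itemize}
Let $h:=h^{f^\pi}$. Given $(X,u)$, the bit $\tilde X_i$ has mean $y_i$ and is independent of $h_{ii'}(\tilde X)/(\tilde X_i-p)$. By multilinearity the latter has mean $g_{ii'}/(c_{j+1}\cdots c_{l-1})$. As $1-p\ge1/2$, Jensen's inequality gives
\[
y_i\,\varphi(g_{ii'}/\theta)\le O_R(1)\,\E\big[\varphi(h_{ii'}(\tilde X)/\theta)\mid X,u\big].
\]
Let $G:=\|h(\cdot)\|_{(b)}^2$. By~\eqref{eq:phi}, the quantity~\eqref{eq:step2} is $O_R\big(\theta b+\E G(\tilde X)/\theta b\big)$.

Write $\tilde X_{\le j}$ and $\tilde X_{>j}$ for the restrictions to the first $j$ classes and to the rest. Given $(X,u,\tilde X_{>j})$, the law of $\tilde X_{\le j}$ has density at most $e^\beta$ with respect to the product measure, where $\beta:=\beta_T+\sum_{s<j}\beta_{T_{t_s}}$. Since $b\ge4d$, Lemma~\ref{lem:pin} and H\"older's inequality give $\E e^{4\beta/b}\le e^{4d}$. The law of $\tilde X_{>j}$ has density at most $e^b$, because the copied coordinates are chosen independently of $X$. Let $\xi$ be independent of everything else, and let $\E_\xi$ average over it alone. Then
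\begin{align*}
\E G(\tilde X)&\le\E\Big[e^{2\beta/b}\big(\E_\xi G(\xi_{\le j},\tilde X_{>j})^{b/2}\big)^{2/b}\Big]\\
&\le e^{2d}\big(\E G(\xi_{\le j},\tilde X_{>j})^{b/2}\big)^{2/b}\le e^{2d+2}K_{f^\pi}(b)^2.
\end{align*}
This is $O(K^2)$ by Lemma~\ref{lem:comp}(ii). Letting $\theta$ decrease to $K/b$ proves~\eqref{eq:goal}.
\end{proof}

\section{Polynomials -- lower bounds on deviations}\label{sec:lb}

We now prove~\eqref{eq:low} by a standard change of measure. We may assume that $L>0$. Let $\eta\in(0,1)$ be small, let $x^*$ attain $M_f(b)$, and put $x:=p+(1-\eta)(x^*-p)$. Then $I(x)\le(1-\eta)b$, and $f(x)-\E f\ge M_f(b)-O(\eta L)$ by Lemma~\ref{lem:comp}(i).

Since $b\ge\ell$, the same lemma applied to vectors $(1-p)e_i$ shows that $\hat f(S)=O(L)$ for $S\neq\emptyset$. So $|f-\E f|=O(N^dL)$ everywhere. Let $\PP_x$ be the product measure with means $x$, under which $f$ has mean $f(x)$. Then
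\begin{equation}\label{eq:rev}
\PP_x\big(f>f(x)-\eta L\big)=\Omega(\eta N^{-d}).
\end{equation}

The log likelihood ratio of $\PP_x$ to $\PP$ is a sum $\sum_iY_i$ of independent terms, with $Y_i\le\ell$ and $\E_xY_i=I_p(x_i)$. For $0<w\le1/p$ we have $w\log^2w=O(\ell)(w\log w-w+1)$, and so $\E_xY_i^2=O(\ell I_p(x_i))$. Using $e^y\le1+y+y^2$ for $y\le1$, we get
\[
\E_x\exp\Big(s\sum_iY_i\Big)\le\exp\big(s(1-\eta)b+O(s^2\ell b)\big)\qquad\text{for }0\le s\le1/\ell.
\]
Hence $\PP_x(\sum_iY_i>(1-\eta/2)b)\le\exp(-\Omega(\eta^2b/\ell))$. If $b\ge C\ell\log N$ with $C$ large, this is at most half of the probability in~\eqref{eq:rev}. It follows that
\[
\PP\big(f>f(x)-\eta L\big)\ge\Omega(\eta N^{-d})\,e^{-(1-\eta/2)b}>e^{-b}.
\]
Choosing $\eta$ small in terms of $\eps$ completes the proof of Theorem~\ref{thm:main}.

\section{Near equality in Finner's inequality}\label{sec:fin}

In this section $H$ is twin-free and $F$ is a non-empty set of its edges. For $e\in F$ let $g_e:[n]^e\to[0,1]$ satisfy $\int g_e\le\gamma$. Suppose that $\eta\le1/2$ and that $\mathcal E\subseteq[n]^{V(H)}$ satisfies
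\begin{equation}\label{eq:near}
Z:=\int1_{\mathcal E}\prod_{e\in F}g_e\ \ge\ \eta\,\gamma^{e(F)/\Delta}.
\end{equation}
Let $\nu$ be the probability measure with density $1_{\mathcal E}\prod_eg_e/Z$. Write $\nu_S$ for the density of its marginal on $S\subseteq V(H)$, and $J(S):=\E_\nu\log\nu_S$. We write $x\approx y$ if $|x-y|=O_H(\log(1/\eta))$.

\begin{lem}\label{lem:ent}
\textup{(i)} $\E_\nu\log g_e\approx0$ and $J(e)\approx\log(1/\gamma)$ for all $e\in F$.

\textup{(ii)} $J(w)\approx0$ if $\deg_F(w)<\Delta$.

\textup{(iii)} $J(S)\approx\sum_{w\in S}J(w)$ for all $S\subseteq V(H)$.
\end{lem}

\begin{proof}
Put $a_e:=-\E_\nu\log g_e\ge0$ and $s_e:=\E_\nu\log(\gamma\nu_e/g_e)$, which is non-negative by Jensen's inequality. Put $\sigma:=J(V(H))-\Delta^{-1}\sum_{e\in F}J(e)$. Substituting the definitions, we find
\begin{equation}\label{eq:slack}
\sigma+\frac1\Delta\sum_es_e+\Big(1-\frac1\Delta\Big)\sum_ea_e=\log\frac{\gamma^{e(F)/\Delta}}Z\le\log\frac1\eta.
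\end{equation}
For $w\notin S$, the quantity $J(w\mid S):=J(S\cup\{w\})-J(S)$ is non-negative and increasing in $S$. Order the vertices in any way, and let $S_w$ be the set of predecessors of $w$. By the chain rule,
\[
\sigma=\sum_w\Big[J(w\mid S_w)-\frac1\Delta\sum_{e\in F:\,w\in e}J(w\mid S_w\cap e)\Big].
\]
Every bracket is non-negative, so~\eqref{eq:slack} gives (i) and $\sigma\approx0$.

Any set $S\not\ni w$ can be $S_w$. Hence $J(w\mid S)\le\Delta\sigma$ if $\deg_F(w)<\Delta$, which gives (ii). Also $J(w\mid S)-J(w\mid S\cap e)\le\Delta\sigma$ whenever $w\in e\in F$. If $\deg_F(w)=\Delta$, we apply this to the $\Delta$ edges at $w$ in turn. They have only $w$ in common, so $J(w\mid S)-J(w)\le\Delta^2\sigma$. The chain rule now gives (iii).
\end{proof}

\begin{cor}\label{cor:cl}
Let $H$ be a clique. If $F=H$ then $J(w)\approx k^{-1}\log(1/\gamma)$ for all $w$. Otherwise $J(w)\approx\log(1/\gamma)$ for some vertex $w$, and $J(w')\approx0$ for all other vertices $w'$.
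\end{cor}

\begin{proof}
By Lemma~\ref{lem:ent}, $\sum_{w\in e}J(w)\approx\log(1/\gamma)$ for all $e\in F$. If $F=H$ these equations determine the $J(w)$. Otherwise the $k$ vertices of a missing edge have $J\approx0$. If no vertex has degree $\Delta$ in $F$, then $\log(1/\gamma)\approx0$ and we are done. If $w$ has degree $\Delta$, an edge joining it to $k-1$ of those $k$ vertices gives $J(w)\approx\log(1/\gamma)$. An edge through $w$ and $w'$ then gives $J(w')\approx0$.
\end{proof}

A \emph{box} is a product of $k$ subsets of $[n]$, called its sides.

\begin{cor}\label{cor:box}
There is $c=c(H,\eta)>0$ such that, if~\eqref{eq:near} holds, then for each $e\in F$ there is a box $B$ with $|B|\le\gamma/c$ and $\int1_Bg_e\ge c\gamma$.
\end{cor}

\begin{proof}
Constants may depend on $H$ and $\eta$. Let $\kappa:=\prod_{w\in e}\nu_w$, a product probability density. Each of the random variables $Y=\log(1/g_e)$, $\log(\gamma\nu_e/g_e)$ and $\log(\nu_e/\kappa)$ has $\E_\nu Y=O(1)$, by Lemma~\ref{lem:ent}. Each also has $\E_\nu e^{-Y}\le1$, so $\E_\nu|Y|=O(1)$. By Markov's inequality there is a set $Q\subseteq[n]^e$ of $\nu_e$-measure at least $1/2$ on which $g_e=\Theta(1)$ and both $\nu_e$ and $\kappa$ are $\Theta(1/\gamma)$. So $Q$ has $\kappa$-measure $\Omega(1)$.

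Partition each coordinate $w$ into the dyadic level sets of $\nu_w$. On $Q$, the other coordinates determine the level of coordinate $w$ up to $O(1)$ possibilities. So the points of $Q$ with some coordinate in a level set of $\nu_w$-measure less than $\alpha$ have $\kappa$-measure $O(\alpha)$. Take $\alpha$ to be a small constant. The rest of $Q$ is covered by at most $\alpha^{-k}$ boxes whose sides are level sets, and so one of them, $B$, meets $Q$ in $\kappa$-measure $\Omega(1)$. As $\kappa=\Theta(1/\gamma)$ throughout $B$, we have $|B|=O(\gamma)$ and $|B\cap Q|=\Omega(\gamma)$.
\end{proof}

\section{Codegrees}\label{sec:cod}

Suppose that $f$ counts the edges of a $d$-uniform hypergraph, possibly with multiple edges. Let $\xi'$ have independent coordinates of mean $2p$. For $i\ne j$ let $c_{ij}:=\xi'_i\xi'_j\partial_i\partial_jf(\xi')$, the codegree of $i$ and $j$ in the subhypergraph induced by $\xi'$. Under the monotone coupling, $\E[\xi_i'\mid\xi]\ge\max\{\xi_i,|\xi_i-p|\}$, and so $|h^f_{ij}|\le\E[c_{ij}\mid\xi]$. Therefore
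\begin{equation}\label{eq:cod}
K_f(b)\le\big(\E\|c\|_{(b)}^b\big)^{1/b}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
Here $\|c\|_2^2=O(f(\xi'))$. For integer $s$, expanding the power gives $\|f(\xi')\|_s\le2^d\|f\|_s$, and so $K_f(s)=O(\sqrt{s\|f\|_s})$. Let $M:=M_f(b)$, and let $A$ be the supremum of $(b/s)^d\|f\|_s$ over integers $s\ge b$, which is finite. By~\eqref{eq:up} and Lemma~\ref{lem:comp}(i),
\[
\E f+\DEV_f(s)=O\big((s/b)^d(\E f+M+\sqrt{bA})\big)\qquad\text{for all integers } s\ge b.
\]
Integrating the tail gives the same bound for $\|f\|_s$. Hence $A=O(\E f+M+b)$, and $K_f(b)=O(\sqrt{b\,\E f}+\sqrt{bM}+b)$. Now apply Theorem~\ref{thm:main} and the inequality $C\sqrt{bM}\le\eps M+C^2b/\eps$.
\end{proof}

\subsection{Copies of $H$}

We now take $f=N_H$ and $d=e(H)$, and let $G'\sim G^{(k)}(n,2p)$. The variables are the potential edges, and $c_{ij}$ counts the copies of $H$ in $G'$ through two given edges. Put
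\[
\lambda:=\log n,\qquad b_0:=N\min\{\delta^2p,\ \delta q\ell\},\qquad m_0:=\delta n^kq.
\]

\begin{prop}\label{prop:K}
There is $C=C(H)$ such that the following holds. Suppose that $p\to0$, and that either
\begin{itemize}
\item[(a)] $\delta=O(1)$ and $\delta nq\ge\lambda^C$, or
\item[(b)] $H$ is a clique, $\delta$ is fixed and $n^kq\ge\lambda^C$.
\end{itemize}
Then $K_f(b)=o(\delta\mu)$ whenever $1\le b=O(b_0)$.
\end{prop}

Call an event \emph{very likely} if it fails with probability $O(\exp(-m_0\lambda^3))$. We have $b=O(m_0\lambda)$, $\|c\|_1\le n^{O(1)}$ and $\delta\mu\ge n^{-O(1)}$. So we may ignore the failure of very likely events in~\eqref{eq:cod}. In this section, exponents written $O(1)$ do not depend on $C$.

\begin{lem}\label{lem:plant}
Fix $a\ge4$ and let $M:=m_0\lambda^a$. If $C$ is large in terms of $a$ and $H$, then it is very likely that
\begin{itemize}
\item[(i)] $G'$ contains at most $\lambda^{O(1)}\mu$ copies of $H$,
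\item[(ii)] every set of at most $M$ edges meets at most $\lambda^{O(1)}\delta\mu$ of these copies, and
\item[(iii)] any $M$ of the entries $c_{ij}$ sum to at most $\delta\mu/\lambda$.
\end{itemize}
\end{lem}

\begin{proof}
Let $j\in\{1,2\}$, and let $\mathcal P$ be a family of at most $M$ sets, each consisting of $j$ potential edges. Let $g$ count the pairs formed by a copy of $H$ in the complete hypergraph and a member of $\mathcal P$ contained in it, such that the other edges of the copy lie in $G'$. With $s:=\lceil M\lambda^2\rceil$, we have $g\le e\|g\|_s$ except with probability $e^{-s}$. This allows a union bound over the $n^{O(M)}$ choices of $\mathcal P$.

By~\eqref{eq:jor}, it is enough to bound the expectation of $g$ given that a set $W$ of $O(s)$ edges is present. We may assume that $W$ contains all edges occurring in $\mathcal P$. Regard $1_W$ as a function on $[n]^k$, and choose $\gamma=\lambda^{O(1)}\delta q$ with $\int1_W\le\gamma$ and $\gamma n^k\ge M$. The conditional expectation is at most $O(\mu)$ times a sum of $O(1)$ terms
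\begin{equation}\label{eq:term}
p^{-e(F)}\int1_{\mathcal E}\prod_{e\in F}1_W .
\end{equation}
Here $F\subseteq H$ has $j$ distinguished edges, and $\mathcal E$ is the set of maps which send them to a member of $\mathcal P$. Part (i) is handled in the same way with no distinguished edges, and then~\eqref{eq:finner} bounds each term by $\lambda^{O(1)}$.

For $j\ge1$, let $S$ be the union of the distinguished edges. Drop their factors $1_W$, view $1_{\mathcal E}$ as a function of the coordinates in $S$, and apply~\eqref{eq:finner} with $D:=\min\{e(F),\Delta\}$. Since $\int1_{\mathcal E}=O(\gamma/n^{j-1})$, the term~\eqref{eq:term} is at most
\[
O(1)\,p^{-e(F)}\gamma^{e(F)/D}(\gamma n)^{-(j-1)/D}\le\lambda^{O(1)}\delta\,(\gamma n)^{-(j-1)/D}.
\]
This gives (ii). In case (a) we have $\gamma n\ge\lambda^C$, so it also gives (iii).

It remains to prove (iii) in case (b). If a term~\eqref{eq:term} with $j=2$ exceeds $\lambda^{-2}$, then~\eqref{eq:near} holds with $\eta=\lambda^{-O(1)}$. By Lemma~\ref{lem:ent}(iii) and Corollary~\ref{cor:cl}, $J(S)\le(|S|/k)\log(1/\gamma)+O(\log\lambda)$. But $\nu_S$ is supported on $O(\gamma n^k)$ points, so $J(S)\ge\log(n^{|S|-k}/\gamma)-O(1)$. As $|S|>k$, these give $\log(\gamma n^k)=O(\log\lambda)$, which is false for large $C$.
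\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K}]
Colour the potential edges with $d$ colours, and let $c^\pi$ count only the copies which use every colour. As $c$ is a constant times the average of $c^\pi$, it suffices to show, for each fixed colouring, that $\|c^\pi\|_{(b)}=o(\delta\mu)$ is very likely.

Consider case (a). If $F\subseteq H$ has at least two edges and spans $v(F)$ vertices, then $n^{v(F)}p^{e(F)}\ge n^kp\,(nq)^{v(F)-k}\ge n^{k+1}pq$. To see this, delete the vertices outside one edge, one at a time. So every partial derivative of $f$ of order at least two has expectation $O(\theta_0)$ in $G'$, where $\theta_0:=\mu/(n^{k+1}pq)$. Applying~\eqref{eq:jor} to each $\partial_i\partial_jf$ with $s=\lceil\lambda\rceil$, we obtain $\E\max_{i,j}c_{ij}\le\lambda^{O(1)}\theta_0$.

The function $\max_{i,j}c^\pi_{ij}$ is increasing and subadditive in each colour class. By Lemma~\ref{lem:del}, it is very likely that deleting at most $m_0\lambda^4$ edges reduces it to $\lambda^{O(1)}\theta_0$. Write $c^\pi=c^0+c^1$, where $c^0$ counts the copies which survive. By Lemma~\ref{lem:plant}(i) and the bound $b=O(\delta^2n^kp)$,
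\[
b\|c^0\|_2^2\le\lambda^{O(1)}b\,\theta_0\mu\le\lambda^{O(1)}\frac{(\delta\mu)^2}{nq}=o\big((\delta\mu)^2\big).
\]
By Lemma~\ref{lem:plant}(ii), $\|c^1\|_1\le\lambda^{a_1}\delta\mu$ for some $a_1=a_1(H)\ge0$. In case (b) we simply take $c^1=c^\pi$, and this last bound follows from Lemma~\ref{lem:plant}(i).

Finally let $M:=m_0\lambda^{2a_1+4}$. The largest $\lfloor M\rfloor$ entries of $c^1$ sum to $o(\delta\mu)$, by Lemma~\ref{lem:plant}(iii). The others are each at most $\|c^1\|_1/M$, so they contribute at most $\sqrt{b/M}\,\|c^1\|_1=o(\delta\mu)$ to $\|c^1\|_{(b)}$.
\end{proof}

\section{Hypergraph counts in $G^{(k)}(n,p)$}\label{sec:var}

Throughout this section $p\to0$ and $\delta=O(1)$. Given $x\ge p$, view $U:=x-p$ as a symmetric function on $[n]^k$ which vanishes on tuples with a repeated entry. For $F\subseteq H$ let $t(F,U):=\int\prod_{e\in F}U$, and let $t^*(F,U)\le(1+o(1))t(F,U)$ be the same average over injective maps. Then
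\begin{equation}\label{eq:exp}
N_H(x)/\mu-1=\sum_{\emptyset\ne F\subseteq H}t^*(F,U)\,p^{-e(F)}.
\end{equation}
For $V:[n]^k\to[0,1]$, let $\Gamma(V)$ be the sum of $t(F,V)p^{-e(F)}$ over those $F\subseteq H$ of maximum degree $\Delta$. If $\int V=\theta q$, then~\eqref{eq:finner} bounds each term by $\theta^{e(F)/\Delta}$.

\subsection{The mean-field approximation}

The uniform tilt $x=(1+\delta)p$ shows that $\Phi(\delta)=O(\delta^2Np)$. If $\delta nq\to\infty$, then planting all edges which meet a set of $\lceil2\delta nq\rceil$ vertices, a hub, shows that $\Phi(\delta)=O(\delta Nq\ell)$. If $H$ is a clique on $s$ vertices, $\delta$ is fixed and $n^kq\to\infty$, then planting a clique on $(\delta^{1/s}+o(1))q^{1/k}n$ vertices gives
\begin{equation}\label{eq:clique}
\Phi(\delta)\le(\delta^{k/s}+o(1))Nq\ell.
\end{equation}
In both situations $\Phi(\delta)=O(b_0)$. The use of~\eqref{eq:finner} in the next lemma follows~\cite{LZ,BGLZ}.

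\begin{lem}\label{lem:split}
Suppose that $\Phi(\delta)=O(b_0)$. There are $\alpha\ge0$ and a symmetric $V:[n]^k\to[0,1]$, with $\int V=\theta q$, such that $\alpha=o(1)$, $\theta=O(\delta)$,
\[
\Phi(\delta)\ge(1-o(1))N\Big(\frac{\alpha^2p}2+\theta q\ell\Big)\qquad\text{and}\qquad e(H)\alpha+\Gamma(V)\ge(1-o(1))\delta.
\]
In particular $\Phi(\delta)=\Theta(b_0)$.
\end{lem}

\begin{proof}
Take a minimiser $x$, which satisfies $x\ge p$. Write $U=U_0+V$, where $V:=U1_{U>\ell^{-2}}$, and let $\alpha:=\int U_0/p$. For $u>\ell^{-2}$ we have $I_p(p+u)\ge(1-o(1))u\ell$, and Jensen's inequality gives $\int I_p(p+U_0)\ge I_p(p+\alpha p)$. As $b_0=o(Np)$, we get $\alpha=o(1)$ and the first inequality. Hence $\alpha,\theta=O(\delta)$. For $u\le\ell^{-2}$ we have $I_p(p+u)=\Omega(u^2\ell^2)$, and so $\int U_0^2=o(\delta q)$.

Now consider~\eqref{eq:exp}. Since $\int U/p=\alpha+o(\delta)$, single edges contribute $e(H)\alpha+o(\delta)$, and larger matchings contribute $o(\delta)$. If $F$ has maximum degree $D\ge2$, expand $U=U_0+V$ and apply~\eqref{eq:finner}. Each resulting term is $O((\delta q)^{e(F)/D}p^{-e(F)})$, which is $O(\delta)$, and is $o(\delta)$ if $D<\Delta$. Any term containing $U_0$ gains a further factor $o(1)$. This proves the second inequality. As $\Gamma(V)=O(\theta)$, one of $\alpha$ and $\theta$ is $\Omega(\delta)$.
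\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nmf}]
We prove~\eqref{eq:nmf} in both cases of Proposition~\ref{prop:K}. Let $b_\pm:=\Phi((1\pm\eps)\delta)$. By Lemma~\ref{lem:split}, $b_\pm=\Theta(b_0)$, and $b_0\gg\ell\log N$ when $C$ is large. We have $L_f(b_\pm)=M_f(b_\pm)=(1\pm\eps)\delta\mu$ and $K_f(b_\pm)=o(\delta\mu)$. So Theorem~\ref{thm:main} gives $\DEV_f(b_-)<\delta\mu<\DEV_f(b_+)$ for large $n$, as required.
\end{proof}

\subsection{The variational problem}

From now on $H$ is twin-free. Suppose that $nq\to\infty$. A fixed template may be \emph{blown up}, by replacing each class with a set of $(1+o(1))c\,q^\tau n$ vertices, these sets being disjoint. Then $a$ becomes a function $V$ on $[n]^k$, and we set $x=p+(1-p)V$. We find that $\int V/q$ tends to the volume, and $I(x)\le(1+o(1))N\ell\int V$. If $\phi$ contributes to the gain and $F$ is the set of edges which meet $S_\phi$, then $\sum_w\tau(\phi(w))=e(F)/\Delta$. So both~\eqref{eq:exp} and $\Gamma(V)$ are at least the gain minus $o(1)$. This also shows that the maps $\phi$ with a given $F$ contribute at most $(\text{volume})^{e(F)/\Delta}$ to the gain.

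Multiplying each size $c(\omega)$ by $y^{\tau(\omega)}$ shows that $\rho_H(ys)\le y\rho_H(s)$ for $y\ge1$. The hub template has one class of exponent $0$ and size $1$, and one class of exponent $1$ and size $s/v_\Delta$. It shows that $\rho_H(s)\le ks/v_\Delta$. Since $\rho_H$ is increasing, it is continuous.

\begin{lem}\label{lem:small}
If $V$ is symmetric and $\int V=\theta q$ with $\theta\le1$, then $\Gamma(V)\le(v_\Delta/k+o(1))\theta+O(\theta^{1+1/\Delta})$.
\end{lem}

\begin{proof}
Terms with $e(F)>\Delta$ are $O(\theta^{1+1/\Delta})$. The others come from the $v_\Delta$ stars $F$ formed by all edges at a vertex of degree $\Delta$. Every other vertex lies in at most $\Delta-1$ edges of $F$. Let $d(y):=\int V(y,\cdot)$ and $B:=\{y:d(y)>q^{1/4}\}$, so that $|B|\le\theta q^{3/4}$. By~\eqref{eq:finner},
\[
t(F,V)\le\int d^{\Delta/(\Delta-1)}\le o(\theta q)+\int1_Bd.
\]
By symmetry, $k\int1_Bd\le\int V+k^2|B|^2=(1+o(1))\theta q$.
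\end{proof}

Applying this to blow-ups, we see that $\rho_H(s)=(1+o(1))ks/v_\Delta$ as $s\to0$.

\begin{lem}\label{lem:temp}
Let $V=V_n$ be symmetric, with $\int V/q\to\theta$ and $\Gamma(V)\to s$. Then $\rho_H(s)\le\theta$.
\end{lem}

\begin{proof}
Fix $\eta>0$, let $\gamma:=(\theta+1)q$, and let $c$ be given by Corollary~\ref{cor:box}. Suppose that there is a box $B$ with $|B|\le\gamma/c$ on which what remains of $V$ has integral at least $c\gamma$. Then remove the part of $V$ lying on $B$ and on its coordinate permutations, and repeat. This stops within $1/c$ steps. Let $V'$ be the part removed. By Corollary~\ref{cor:box}, each term of $\Gamma(V'+(V-V'))$ which involves $V-V'$ is $O(\eta)$. So $\Gamma(V')\ge s-O(\eta)-o(1)$.

The sides of the boxes partition $[n]$ into boundedly many parts, of measures $\zeta_1,\zeta_2,\dots$. A \emph{cell} is a product of $k$ parts, and $V'$ is supported on cells of measure $O(q)$. Pass to a subsequence along which the number of parts and the list of these cells are constant, each of these cells has measure $o(q)$ or $\Theta(q)$, and the limits
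\[
\tau_j:=\lim\min\{1,\log\zeta_j/\log q\}
\]
exist. Delete from $V'$ the cells of measure $o(q)$. By~\eqref{eq:finner} this changes $\Gamma(V')$ by $o(1)$. On each remaining cell the exponents $\tau_j$ sum to $1$.

For each $n$ we now have a template with $\Omega=[n]$ and $a=V'$, in which a vertex of part $j$ has exponent $\tau_j$ and size $1/(nq^{\tau_j})$. Its volume is $\int V'/q\le\theta+o(1)$.

To bound its gain, split $t(F,V')p^{-e(F)}$ according to the parts $j(w)$ to which the vertices $w$ are sent. A non-zero piece sends each edge of $F$ to a cell of measure $\Theta(q)$, so it is at most
\[
p^{-e(F)}\prod_w\zeta_{j(w)}=\Theta(1)\prod_w\zeta_{j(w)}^{1-\deg_F(w)/\Delta}.
\]
This is $o(1)$ unless every $w$ with $\tau_{j(w)}>0$ has $\deg_F(w)=\Delta$. In that case $F$ is exactly the set of edges which meet such vertices, and $p^{e(F)}=\prod_wq^{\tau_{j(w)}}$. So the piece is precisely the contribution of the same maps to the gain. The gain is therefore at least $s-O(\eta)-o(1)$. Let $n\to\infty$ and then $\eta\to0$.
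\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Let $\Psi(\delta)$ be $\binom nk$ times the minimum in the statement. It is increasing, and $\Psi(y\delta)\le y^2\Psi(\delta)$ for $y\ge1$. By~\eqref{eq:nmf}, it suffices to prove that $\Phi(\delta)=(1+o(1))\Psi(\delta)$. We shall only use that $\delta nq\to\infty$. We may assume that $\delta$ converges.

Suppose that $\delta\to0$. Plant a hub of $\lfloor snq/v_\Delta\rfloor$ vertices, and raise all other probabilities to $(1+(\delta-s)/e(H))p$. The single edges and the stars in~\eqref{eq:exp} contribute at least $(1-o(1))\delta$, and for the optimal $s$ the cost is at most $(1+o(1))\Psi(\delta)$. Applying this with a slightly larger $\delta$ gives $\Phi(\delta)\le(1+o(1))\Psi(\delta)$.

Conversely, take $\alpha$ and $\theta$ from Lemma~\ref{lem:split}, and let $s:=v_\Delta\theta/k$. Then $\rho_H(s)\le\theta$, and Lemma~\ref{lem:small} gives $e(H)\alpha+s\ge(1-o(1))\delta$. Hence $\Phi(\delta)\ge(1-o(1))\Psi(\delta)$.

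If $\delta$ has a positive limit, then $\Psi(\delta)=(\rho_H(\delta)+o(1))Nq\ell$. The upper bound on $\Phi$ follows by blowing up templates. The lower bound follows from Lemmas~\ref{lem:split} and~\ref{lem:temp}, as $\alpha=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clique}]
We have shown that~\eqref{eq:nmf} holds, so we need only evaluate $\Phi(\delta)$.

If $nq\to\infty$ then $\Phi(\delta)=(\rho_H(\delta)+o(1))Nq\ell$, by the previous proof. As in Corollary~\ref{cor:cl}, a map $\phi$ which contributes to the gain either has all exponents $1/k$, or has one exponent $1$ and the others $0$. Let $\theta_1$ and $\theta_2$ be the volumes of the corresponding two types of $k$-tuples. The gain is at most $\theta_1^{s/k}+s\theta_2/k$, which is convex. Hence $\rho_H(\delta)\ge\min\{\delta^{k/s},k\delta/s\}$, and the clique and the hub attain this.

Suppose that $nq\to0$, and take $V$ from Lemma~\ref{lem:split}. If $t(F,V)=\Omega(p^{e(F)})$ along a subsequence for some non-empty $F\ne H$, then Corollary~\ref{cor:cl} gives a vertex with $J(w)\ge\log(1/q)-O(1)$. This is impossible, as $J(w)\le\log n$. So $\delta-o(1)\le\Gamma(V)\le\theta^{s/k}+o(1)$, which matches~\eqref{eq:clique}.
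\end{proof}

\subsection{Simple templates do not suffice}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Take disjoint vertex sets $A$, $B$ and $C$, of sizes $3$, $2$ and $5$. Each $*$ below denotes a new vertex. The edges of $H$ are:
\begin{itemize}
\item ten edges $\{a,a',*,*\}$ for each pair $a,a'\in A$,
\item two edges $\{b,c,c',*\}$ for each $b\in B$ and each pair $c,c'\in C$, and
\item the five $4$-subsets of $C$.
\end{itemize}
To make $H$ connected, identify a starred vertex of the first kind of edge with one of the second. Then $e(H)=75$ and $\Delta=20$, the vertices of degree $\Delta$ are those of $A\cup B\cup C$, and $H$ is twin-free.

Consider a template of volume $\theta\ge1$. The maps $\phi$ for which some edge misses $S_\phi$ contribute $O(\theta^{74/20})$ to the gain. For the other maps, the exponents sum to $1$ on every edge and vanish on starred vertices. This forces exponent $1/4$ on $C$ and $1/2$ on $A\cup B$.

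Take a class of exponent $0$ and size $1$, a class of exponent $1/4$ and size $z$, and two classes of exponent $1/2$ and sizes $y_1$ and $y_2$. Send $A$ to the first of these two and $B$ to the second, and let $a$ be the indicator of the three types of tuple used. These have volumes $\theta_1=6y_1^2$, $\theta_2=12y_2z^2$ and $\theta_3=z^4$, and the gain is at least
\[
y_1^3y_2^2z^5=(\theta_1/6)^{3/2}(\theta_2/12)^2\theta_3^{1/4}.
\]
Subject to $\theta_1+\theta_2+\theta_3=\theta$, this has maximum $\kappa\theta^{15/4}$ for a constant $\kappa$, attained only when $\theta_1:\theta_2:\theta_3=6:8:1$.

In a simple template the leading term of the gain, if it is non-zero, is given by the same formula with $y_1=y_2$, and the volume is at least $\theta_1+\theta_2+\theta_3$. The condition $y_1=y_2$ reads $\theta_2^2=24\theta_1\theta_3$, which the maximiser violates. By compactness, a simple template of volume $\theta$ has gain at most $\kappa'\theta^{15/4}+O(\theta^{74/20})$ for some $\kappa'<\kappa$. The result follows for large $\delta$.
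\end{proof}

\section{Concluding Remarks}\label{sec:conc}

Theorem~\ref{thm:main} does not give the asymptotic rate when $K_f(b)$ is comparable with $L_f(b)$. This is what happens for triangles in the normal regime of $G(n,m)$, where the fluctuations come from the non-linear part of the polynomial. It would be interesting to capture this effect in general. Let $\sigma(x)^2$ be the variance of the terms of degree at least two in the orthogonal expansion of $f$ under $\PP_x$.

\begin{question}
Under what general conditions is $\DEV_f(b)$ asymptotic to the maximum of $f(x)-\E f+\sigma(x)\sqrt{2(b-I(x))}$ over $x$ with $I(x)\le b$?
\end{question}

Theorem~\ref{thm:nmf} holds for every $H$, but we have evaluated $\Phi$ only when $H$ is twin-free. With twins, near equality in Finner's inequality no longer forces a dense box. Also, although $\rho_H$ does not involve $n$ or $p$, we have no bound on the number of classes that a good template needs.

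\begin{question}
Is the rate for fixed $\delta$ given by $\rho_H(\delta)$ for every $H$? Is the infimum defining $\rho_H(\delta)$ attained by a template whose number of classes is bounded in terms of $H$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AOG} J.~D. Alvarado, L. Gon\c{c}alves de Oliveira and S. Griffiths, Moderate deviations of triangle counts in sparse Erd\H{o}s--R\'enyi random graphs $G(n,m)$ and $G(n,p)$, arXiv:2305.04326.

\bibitem{Aug} F. Augeri, Nonlinear large deviation bounds with applications to Wigner matrices and sparse Erd\H{o}s--R\'enyi graphs, \emph{Ann. Probab.} 48 (2020).

\bibitem{Aus} T. Austin, The structure of low-complexity Gibbs measures on product spaces, \emph{Ann. Probab.} 47 (2019).

\bibitem{BB} A. Basak and R. Basu, Upper tail large deviations of regular subgraph counts in Erd\H{o}s--R\'enyi graphs in the full localized regime, \emph{Comm. Pure Appl. Math.} 76 (2023).

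\bibitem{BK} A. Basak and S. Karmakar, Upper tail bounds for irregular graphs, preprint, 2025.

\bibitem{BM} A. Basak and S. Mukherjee, Universality of the mean-field for the Potts model, \emph{Probab. Theory Related Fields} 168 (2017).

\bibitem{BGLZ} B.~B. Bhattacharya, S. Ganguly, E. Lubetzky and Y. Zhao, Upper tails and independence polynomials in random graphs, \emph{Adv. Math.} 319 (2017).

\bibitem{CD} S. Chatterjee and A. Dembo, Nonlinear large deviations, \emph{Adv. Math.} 299 (2016).

\bibitem{CHMS} A. Cohen Antonir, M. Harel, F. Mousset and W. Samotij, Upper tails for irregular graphs beyond the mean-field regime, arXiv:2606.14564.

\bibitem{CDP} N.~A. Cook, A. Dembo and H.~T. Pham, Regularity method and large deviation principles for the Erd\H{o}s--R\'enyi hypergraph, \emph{Duke Math. J.} 173 (2024).

\bibitem{CN} N.~A. Cook and N. Nguyen, Upper tails for homomorphism counts in sparse random hypergraphs, preprint, 2025.

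\bibitem{Eld} R. Eldan, Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations, \emph{Geom. Funct. Anal.} 28 (2018).

\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} 20 (1992).

\bibitem{HMS} M. Harel, F. Mousset and W. Samotij, Upper tails via high moments and entropic stability, \emph{Duke Math. J.} 171 (2022).

\bibitem{HMS2} M. Harel, F. Mousset and W. Samotij, Upper tails for arithmetic progressions revisited, arXiv:2409.08383.

\bibitem{JKR} V. Jain, F. Koehler and A. Risteski, Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective, \emph{Proc. STOC} (2019).

\bibitem{JOR} S. Janson, K. Oleszkiewicz and A. Ruci\'nski, Upper tails for subgraph counts in random graphs, \emph{Israel J. Math.} 142 (2004).

\bibitem{JR} S. Janson and A. Ruci\'nski, The deletion method for upper tail estimates, \emph{Combinatorica} 24 (2004).

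\bibitem{KS} G. Kozma and W. Samotij, Lower tails via relative entropy, \emph{Ann. Probab.} 51 (2023).

\bibitem{LMY} D. Lacker, S. Mukherjee and L.~C. Yeung, Mean field approximations via log-concavity, \emph{Int. Math. Res. Not.} (2024).

\bibitem{LiuZ} Y.~P. Liu and Y. Zhao, On the upper tail problem for random hypergraphs, \emph{Random Structures Algorithms} 58 (2021).

\bibitem{LZ} E. Lubetzky and Y. Zhao, On the variational problem for upper tails in sparse random graphs, \emph{Random Structures Algorithms} 50 (2017).

\bibitem{Mel} R. Meller, Moment estimates for chaoses with regular moment growth, arXiv:2610.05829.

\bibitem{Mon} A. Montanari, Estimating random variables from random sparse observations, \emph{European Trans. Telecommun.} 19 (2008).

\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA} (2012).

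\bibitem{Tal} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995).

\end{thebibliography}

\end{document}
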